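\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,times}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Bas}{\mathfrak{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ker}{\operatorname{Ker}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Residual solvability of arrangement groups]{Iterated double coverings and
a line arrangement group which is not residually solvable}
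\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a real line arrangement for which the derived series of the
fundamental group of the complex complement has non-trivial intersection.
More precisely, a single non-trivial element dies in every elementary amenable
quotient, in every torsion quotient, and in every quotient satisfying a law.
The arrangement becomes supersolvable after adding one line.

The proof converts diagrams of linear maps between arrangement complements
into commutation relations between two meridians. We apply this to a diagram
which imitates the double covering $\xi\mapsto 1-\xi^2$, whose iterated
monodromy group is the Basilica group.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

The fundamental group of the complement of a complex hyperplane arrangement is
called an arrangement group. By taking generic sections, the study of these
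groups reduces to arrangements of lines. Free groups and pure braid groups are
the basic examples.

Most of the usual invariants of an arrangement group are read off from small
quotients. The lower central series involves nilpotent quotients. The Alexander
invariant, the first characteristic variety and the first homology of the Milnor
fiber involve metabelian quotients, and the algebraic fundamental group involves
finite ones. It is a long-standing question whether such quotients detect every
element, that is, whether arrangement groups are residually nilpotent,
residually solvable, or residually finite. The last version is a special case of
a question of Zariski on plane curves. We refer to \cite{fr-II, cfr, graphic}
for background. The following is known.
\begin{itemize}
\item
The groups of supersolvable (fiber-type) arrangements are residually
torsion-free nilpotent \cite{fr-lcs, fr-pure} and linear \cite{ccp}.
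\item
The groups of Coxeter arrangements are residually torsion-free nilpotent
\cite{marin}.
\item
Several families of arrangement groups embed in products of free groups. The
group of a decomposable arrangement either has a conjugation-free presentation
or fails to be residually nilpotent \cite{cfr}.
\item
The groups of graphic arrangements are torsion-free and residually finite
\cite{graphic}.
\item
Outside the world of arrangements, some smooth projective varieties have
fundamental groups which are not residually finite \cite{toledo}.
\end{itemize}

In this paper we show that residual solvability fails, and that it cannot be
restored by admitting much larger quotients. For a line arrangement $\A$ in
$\CP^2$, we write $G(\A)$ for the fundamental group of the complement.

\begin{theorem}
\label{thm:intro1}
(See Theorem \ref{thm:main}.)
There are an arrangement $\A$ of at most $527$ real lines in $\CP^2$ and an
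element $c\neq 1$ of $G(\A)$ which lies in every term of the derived series.
Moreover, $c$ is killed by every homomorphism from $G(\A)$ to an elementary
amenable group, to a torsion group, or to a group satisfying a non-trivial law.
\end{theorem}

Thus there is an essential loop which lifts to a closed loop in every tower of
abelian coverings, of finite or infinite degrees. The same loop shows that
$G(\A)$ is neither residually nilpotent nor residually finite. On the other
hand, adding one line to $\A$ gives a supersolvable arrangement, whose group has
all of these residual properties.

Theorem \ref{thm:intro1} is deduced from a general construction. Its input is a
finite diagram of arrangement complements and linear maps. The diagram
determines a subset $\cO_0$, in general not a subgroup, of one of the
fundamental groups $\pi$ occurring in it.

\begin{theorem}
(See Theorem \ref{thm:criterion}.)
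Every linear diagram gives a real line arrangement $\A$ and elements
$c_g\in G(\A)$, $g\in\pi$, such that $c_g=1$ exactly when $g\in\cO_0$. If no
solvable quotient of $\pi$ separates $g$ from $\cO_0$, then $c_g$ dies in every
solvable quotient of $G(\A)$. The same holds for any class of groups closed
under subgroups, quotients and extensions.
\end{theorem}

The paper proceeds as follows. In \S\ref{sec:general} we state the standard
facts that we use. In \S\ref{sec:diagram} we attach a line arrangement to a
linear diagram and prove Theorem \ref{thm:criterion}. The main point is to
determine along which paths two distinguished meridians commute.

In \S\ref{sec:double} and \S\ref{sec:twisted} we study a twisted conjugacy class
defined by the double covering $\xi\mapsto 1-\xi^2$. This map is not linear, but
in \S\ref{sec:hexagon} we imitate it, on commutator subgroups, by a hexagon of
linear maps. Theorem \ref{thm:intro1} is proved in \S\ref{sec:conclusion}.

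\medskip

\noindent
{\bf Notation and Convention.}
\begin{itemize}
\item
Paths are composed from left to right, and monodromy acts on the right.
\item
We put $[g,h]=ghg^{-1}h^{-1}$. The derived series of a group $\Gamma$ is written
$\Gamma\supset\Gamma'\supset\Gamma''\supset\cdots\supset\Gamma^{(k)}\supset\cdots$.
\item
All vector spaces are complexifications of finite dimensional real vector
spaces, so we may speak of real vectors, real linear maps and real lines.
\end{itemize}

\section{Generalities on fundamental groups}
\label{sec:general}

We use the following well-known facts. Part (2) is the theorem of Zariski
\cite{zariski}, written for cones. Part (3) is a special case of
\cite[Lemma 1.5]{nori}.

\begin{lemma}
\label{lem:standard}
\begin{enumerate}
\item
Let $D$ be an analytic hypersurface in a connected complex manifold $X$. Then
$\pi_1(X\smallsetminus D)\to\pi_1(X)$ is surjective. Its kernel is normally
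generated by meridians, one for each irreducible component of $D$.
\item
Let $Z$ be the complement of an essential central arrangement in $\C^3$. Let $L$
be a plane through the origin which does not contain the intersection line of
any two planes of the arrangement. Then $\pi_1(L\cap Z)\to\pi_1(Z)$ is
surjective.
\item
Let $X\to S$ be a smooth surjective morphism of smooth connected complex
varieties with connected fibers $X_s$. For all $s$ in a dense Zariski open
subset of $S$, the sequence $\pi_1(X_s)\to\pi_1(X)\to\pi_1(S)\to 1$ is exact.
\end{enumerate}
\end{lemma}

\begin{definition}
A non-empty class $\cC$ of groups is \emph{closed} if it is stable under
isomorphisms, subgroups, quotients and extensions.
\end{definition}

\begin{example}
\label{ex:classes}
The finite groups, the solvable groups, the torsion groups, and the groups
satisfying some non-trivial law form closed classes. So do the
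\emph{subexponentially amenable} groups. These form the smallest closed class
which contains the finitely generated groups of subexponential growth and is
stable under directed unions. Every elementary amenable group is
subexponentially amenable.
\end{example}

\section{Linear diagrams and line arrangements}
\label{sec:diagram}

\subsection{Linear diagrams}

\begin{definition}
\label{def:diagram}
A \emph{linear diagram} consists of the following data.
\begin{itemize}
\item
A finite connected bipartite graph without multiple edges. Its vertices are
divided into sources and sinks, and each edge $e$ goes from a source $s(e)$ to a
sink $t(e)$.
\item
For each vertex $i$, a vector space $V_i$ and a real vector $\nu_i\in V_i$.
\item
For each edge $e$, a real linear map $\varphi_e:V_{s(e)}\to V_{t(e)}$ sending
$\nu_{s(e)}$ to $\nu_{t(e)}$.
\item
For each sink $t$, a non-empty finite set $\cL_t$ of real linear forms on $V_t$,
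each taking the value $1$ at $\nu_t$.
\end{itemize}
We require:
\begin{itemize}
\item[($*$)]
For each sink $t$, the map $\ell\mapsto\ell\circ\varphi_e$ is injective on
$\cL_t$ for all but at most one of the edges $e$ ending at $t$.
\end{itemize}
\end{definition}

For a source $s$, let $\cL_s$ be the set of all forms $\ell\circ\varphi_e$ with
$s(e)=s$ and $\ell\in\cL_{t(e)}$. For every vertex $i$, put
\[
Z_i=\{z\in V_i\mid \ell(z)\neq 0\text{ for all }\ell\in\cL_i\},
\qquad \pi(i)=\pi_1(Z_i,\nu_i).
\]
Then $\varphi_e$ maps $Z_{s(e)}$ to $Z_{t(e)}$, and we denote the induced
homomorphism also by $\varphi_e$. The set $Z_i^+$ where all $\ell\in\cL_i$ have
positive real part is convex and contains $\nu_i$. Hence a path in $Z_i$ with
both ends in $Z_i^+$ defines an element of $\pi(i)$. Put
\[
\cO=\Bigl\{\bigl(\varphi_e(\beta_{s(e)})^{-1}\beta_{t(e)}\bigr)_e\ \Big|\
(\beta_i)\in\prod_i\pi(i)\Bigr\}\subset\prod_e\pi(t(e)).
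\]
We assume throughout that an edge $e_0$ from $s_0$ to $t_0$ is given, such that
$\varphi_{e_0}:\pi(s_0)\to\pi(t_0)$ is surjective. Writing the
$e_0$-coordinate first, put
\[
\cO_0=\{g\in\pi(t_0)\mid (g,1,\dots,1)\in\cO\}.
\]

\begin{theorem}
\label{thm:criterion}
Let $n=2+\sum_e\#\cL_{t(e)}$. There are an arrangement $\A$ of at most
$n+\binom n2-1$ real lines in $\CP^2$, which becomes supersolvable after adding
one line, and elements $c_g\in G(\A)$ for $g\in\pi(t_0)$, with the following
properties.
\begin{enumerate}
\item
$c_g=1$ if and only if $g\in\cO_0$.
\item
Let $\cC$ be a closed class. Suppose that $g\in M\cO_0$ for every normal
subgroup $M$ of $\pi(t_0)$ with $\pi(t_0)/M\in\cC$. Then every homomorphism from
$G(\A)$ to a group in $\cC$ kills $c_g$.
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section.

\subsection{A family of arrangements}
\label{sec:family}

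Put $V=\bigoplus_iV_i$ and $\nu=(\nu_i)\in V$. For each pair $j=(e,\ell)$ with
$\ell\in\cL_{t(e)}$, define linear forms on $V$ by
\[
u_j(z)=\ell(\varphi_e(z_{s(e)})),\qquad v_j(z)=\ell(z_{t(e)}),\qquad d_j=v_j-u_j.
\]
Since $u_j(\nu)=v_j(\nu)=1$, the forms $d_j$ are defined on $V/\C\nu$.

\begin{lemma}
\label{lem:slopes}
Each of the forms $d_j$ and $d_j-d_k$ ($j\neq k$) has non-zero restriction to
some $V_i$ with $i\neq s_0$.
\end{lemma}

\begin{proof}
For $d_j$, and for $d_j-d_k$ with $v_j\neq v_k$, we can take a sink $i$. If
$v_j=v_k$, then $j$ and $k$ belong to different edges with the same sink. These
edges have different sources, and $d_j-d_k=u_k-u_j$ is non-zero on the spaces of
both sources.
\end{proof}

Let $S\subset V/\C\nu$ be the set where none of these forms vanishes. Define
\begin{align*}
Y&=\{z\in V\mid u_jv_j\neq 0\text{ for all $j$, and the $u_j/v_j$ are
distinct and}\neq 1\},\\
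Y^\circ&=\{z\in Y\mid z\bmod\C\nu\in S\},\\
Y^+&=\{z\in Y\mid \Re u_j>0,\ \Re v_j>0\text{ for all }j\}.
\end{align*}
Note that $Y\subset\prod Z_i$ and $Y^+\subset\prod Z_i^+$.

For $z\in Y^\circ$, consider the following $n$ lines in the $(x,y)$-plane:
\[
H_0:\ y=0,\qquad H_1:\ y=1,\qquad L_j:\ x=(1-y)\,u_j(z)+y\,v_j(z).
\]
None of them is vertical, and $H_0,H_1$ are the only parallel pair. Add the
vertical line through each of their intersection points in $\C^2$, and let
$\A(z)$ be the resulting arrangement in $\CP^2$. It has at most $n+\binom n2-1$
lines. \emph{The line at infinity does not belong to $\A(z)$.} If we add it,
then the common point of the vertical lines is joined to every other
intersection point, so the arrangement becomes supersolvable.

Let $B\subset\C$ be the complement of the abscissas of the vertical lines.
Replacing $z$ by $z-x\nu$ translates the arrangement horizontally, so
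\[
B=\{x\in\C\mid z-x\nu\in Y\}.
\]
Thus $B$ is the fiber of $Y^\circ\to S$ through $z$. In particular
Lemma \ref{lem:standard} (3) applies to $Y^\circ\to S$. We call $z$
\emph{general} if it lies over the open set given there, so that
\begin{equation}
\label{eq:nori}
\pi_1(B,0)\longrightarrow\pi_1(Y^\circ,z)\longrightarrow\pi_1(S)
\end{equation}
is exact.

For $z\in Y$, put
\[
\Sigma_z=\{y\in\C\smallsetminus\{0,1\}\mid (1-y)u_j(z)+yv_j(z)\neq 0
\text{ for all }j\}.
\]
These punctured lines form a fiber bundle over $Y$. Its restriction to $B$ is
the complement $U_0$ of $\A(z)$ in $\C^2$. In the coordinate $r=y/(1-y)$,
\begin{equation}
\label{eq:cylinder}
\Sigma_z=\C^\times\smallsetminus\bigl(\{-1\}\cup\{-u_j(z)/v_j(z)\}_j\bigr).
\end{equation}
We use the two ends $0^+$ and $+\infty$ of the positive real $r$-axis as
tangential base points. Let $F=\pi_1(\Sigma_z,0^+)$, and let $P$ be the set of
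homotopy classes of paths in $\Sigma_z$ from $0^+$ to $+\infty$. The group $F$
acts freely and transitively on $P$ from the left. Let $a$ and $b$ be the small
positive loops around $r=0$ and $r=\infty$ at these base points. They are
meridians of $H_0$ and $H_1$. For $\gamma\in P$, put
\[
c(\gamma)=[a,\gamma b\gamma^{-1}]\in F.
\]
A loop $\omega$ in $Y$ acts on $F$ and on $P$ by monodromy, and
$c(\gamma^\omega)=c(\gamma)^\omega$. Over $Y^+$, the positive real axis avoids
the punctures. It defines the \emph{straight path} $\alpha\in P$, which is fixed
by all loops in $Y^+$.

\begin{lemma}
\label{lem:kernel}
Let $z\in Y^\circ\cap Y^+$ be general, and let $\rho:F\to G=G(\A(z))$ be induced
by the inclusion of the fiber over $x=0$. Let $\Omega\subset P$ be the orbit of
$\alpha$ under $\pi_1(Y,z)$.
\begin{enumerate}
\item
$\Ker\rho$ is the normal closure in $F$ of $\{c(\gamma)\mid\gamma\in\Omega\}$.
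\item
If a loop $\omega$ in $Y^\circ$ becomes null-homotopic in $S$, then there is
$h\in G$ such that $\rho(w^\omega)=h^{-1}\rho(w)h$ for all $w\in F$.
\end{enumerate}
\end{lemma}

\begin{proof}
The base point $0^+$ gives a section of $U_0\to B$. Hence
$\pi_1(U_0)=F\rtimes\pi_1(B)$, where $\pi_1(B)$ acts by monodromy. Together with
\eqref{eq:nori}, this proves (2).

Next we show that $\Omega$ is a single $\pi_1(B)$-orbit. By
Lemma \ref{lem:standard} (1), every element of $\pi_1(Y,z)$ is represented by a
loop $\omega$ in $Y^\circ$. For a large real number $T$, the translate
$\omega+T\nu$ lies in $Y^\circ\cap Y^+$. Join $z$ to $z+T\nu$ by a path in
$B\cap\{\Re x\leq 0\}$. This path also lies in $Y^\circ\cap Y^+$. We obtain a
loop $\omega'$ at $z$ which fixes $\alpha$ and has the same image in $\pi_1(S)$
as $\omega$. By \eqref{eq:nori}, $\omega=\omega'\omega''$ with $\omega''$ coming
from $\pi_1(B)$. Hence $\alpha^\omega=\alpha^{\omega''}$.

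Let $N$ be the normal closure in (1). We have just seen that $N$ is the normal
closure of $c(\alpha)$ in $\pi_1(U_0)$. The group $G$ is the quotient of
$\pi_1(U_0)$ by a meridian of the line at infinity.

For large $|x|$, use the coordinate $y/x$ on the fibers. The punctures are $0$,
$1/x$, and points tending to the distinct non-zero numbers $1/d_j(z)$. Let
$\delta$ be the loop on which $y/x$ is a generic constant and $x$ runs around
the circle $|x|=T$, starting at $-T$. Up to orientation, $\delta$ is a meridian
of the line at infinity. Along $\delta$, the puncture $1/x$ turns once around
$0$, while the other punctures stay in small disjoint discs. So the group of the
fiber over $-T$ has a free basis $a',b',m_j$ such that $\delta$ fixes the $m_j$
and conjugates $a'$ and $b'$ by $(a'b')^{\pm1}$. Here $a'$ and $b'$ generate the
group of a twice punctured disc which contains the straight path.

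Move the base point to $x=0$ inside $B\cap\{\Re x\leq 0\}$. Then $[a',b']$ and
$c(\alpha)$ have the same normal closure in $F$. Consequently $N$ dies in $G$,
and $\delta$ acts trivially on $F/N$. The image of $\delta$ is part of a free
basis of $\pi_1(B)$. We can therefore choose a splitting
$\pi_1(U_0)/N=(F/N)\rtimes\pi_1(B)$ in which $\delta$ belongs to the second
factor. Then
\[
G=(F/N)\rtimes\bigl(\pi_1(B)/\langle\!\langle\delta\rangle\!\rangle\bigr),
\]
which proves (1).
\end{proof}

\subsection{Non-trivial commutators}

Let $z\in Y$, and let $e$ be an edge from $s$ to $t$. The map
\[
y\longmapsto(1-y)\varphi_e(z_s)+yz_t
\]
sends $\overline{\Sigma}_z=\Sigma_z\cup\{0,1\}$ into $Z_t$. It takes
$\gamma\in P$ to a path from $\varphi_e(z_s)$ to $z_t$. For $z\in Y^+$, this path
defines an element $\tau_e(\gamma)\in\pi(t)$. Write $\tau=(\tau_e)_e$. We have
$\tau(\alpha)=1$. If $\omega=(\omega_i)$ is a loop in $Y$, then following the two
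ends of the path gives
\begin{equation}
\label{eq:rule}
\tau_e(\gamma^\omega)=\varphi_e(\omega_s)^{-1}\,\tau_e(\gamma)\,\omega_t.
\end{equation}
In particular $\tau(\Omega)\subset\cO$.

\begin{lemma}
\label{lem:nontrivial}
In the situation of Lemma \ref{lem:kernel}, if $\tau(\gamma)\notin\cO$, then
$\rho(c(\gamma))\neq 1$.
\end{lemma}

\begin{proof}
Put $\overline F=\pi_1(\overline\Sigma_z,0)$ and $b_0=\alpha b\alpha^{-1}$. Since
$\alpha$ is an embedded arc, $F$ is the free product of the free group
$\langle a,b_0\rangle$ and a subgroup which maps isomorphically onto
$\overline F$. For $w\in F$, the value $\tau(w\alpha)$ depends only on the image
$\overline w\in\overline F$. Let $\Delta\subset\overline F$ be the set of those
$\overline w$ with $\tau(w\alpha)\notin\cO$.

Define a bilinear form on $\Z[\overline F]$ by putting $\langle g,h\rangle=1$ if
$g^{-1}h\in\Delta$, and $\langle g,h\rangle=0$ otherwise, for
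$g,h\in\overline F$. Let $\mathsf H$ be the Heisenberg group
$\Z[\overline F]\times\Z[\overline F]\times\Z$ with product
\[
(p,q,k)(p',q',k')=(p+p',\,q+q',\,k+k'+\langle p,q'\rangle).
\]
The group $\overline F$ acts on $\mathsf H$ by left multiplication on the first
two factors. Define $F\to\mathsf H\rtimes\overline F$ by $a\mapsto(1,0,0)$,
$b_0\mapsto(0,1,0)$, and by the isomorphism onto $\overline F$ on the other free
factor. It sends $wb_0w^{-1}$ to an element $(0,\overline w,k)$. Hence it sends
$c(w\alpha)=[a,wb_0w^{-1}]$ to $(0,0,\langle 1,\overline w\rangle)$.

So this homomorphism kills $c(\gamma)$ if and only if $\tau(\gamma)\in\cO$. Since
$\tau(\Omega)\subset\cO$, it vanishes on $\Ker\rho$ by
Lemma \ref{lem:kernel} (1).
\end{proof}

\subsection{Separating the edges}

To find trivial commutators, we first treat the punctures belonging to different
edges separately. For an edge $e$ from $s$ to $t$, let
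$W_e\subset Z_s\times Z_t$ be the set where the numbers $u_j/v_j$, for
$j=(e,\ell)$ with $\ell\in\cL_t$, are distinct. Over $W_e$ we have the bundle of
punctured cylinders
\[
\Sigma^e=\C^\times\smallsetminus\{-u_j/v_j\mid j=(e,\ell),\ \ell\in\cL_t\}.
\]
Let $W\subset\prod Z_i$ be the set of points which project to $W_e$ for every
$e$. It is a dense Zariski open set. Fix a real base point
$\zeta\in W\cap\prod Z_i^+$.

Define the group $F_e$, the set of paths $P_e$ and the straight path
$\alpha_e\in P_e$ for $\Sigma^e$ as before. Let $\Omega_e\subset P_e$ be the
orbit of $\alpha_e$ under $\pi_1(W_e)$. For $\gamma\in P_e$, cut off at a large
positive value of $r$, define $\tau_e(\gamma)\in\pi(t)$ as the image of $\gamma$
under $r\mapsto\varphi_e(\zeta_s)+r\zeta_t$. Then $\tau_e(\alpha_e)=1$, and
\eqref{eq:rule} holds for loops in $W_e$.

\begin{lemma}
\label{lem:saturation}
Let $\gamma_e\in\Omega_e$ be given for all $e$, and suppose that
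$(\tau_e(\gamma_e))_e\in\cO$. Then there is $\omega\in\pi_1(W,\zeta)$ such that
$\alpha_e^\omega=\gamma_e$ for all $e$.
\end{lemma}

\begin{proof}
For an edge $e$ from $s$ to $t$, let $N_e$ be the kernel of the surjection
$\pi_1(W_e)\to\pi(s)\times\pi(t)$. Let $I$ be the image of $\pi_1(W)$ in
$\prod_e\pi_1(W_e)$.

\emph{Step 1. The group $I$ contains $\prod_eN_e$.}
The complement of $W_e$ in $Z_s\times Z_t$ is the union of the hypersurfaces
\[
\ell(\varphi_ez_s)\,\ell'(z_t)=\ell'(\varphi_ez_s)\,\ell(z_t)
\qquad(\ell\neq\ell'\in\cL_t).
\]
If $\ell\circ\varphi_e\neq\ell'\circ\varphi_e$, these two forms are linearly
independent, because both are $1$ at $\nu_s$. The hypersurface is then an
irreducible quadric involving both $z_s$ and $z_t$. Otherwise it is the
hyperplane $\ell(z_t)=\ell'(z_t)$. By ($*$) and the absence of multiple edges,
different edges give different irreducible hypersurfaces in $\prod Z_i$.

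Hence a meridian in $W$ of a hypersurface belonging to $e$ maps to a meridian in
$\pi_1(W_e)$, and to $1$ in all other factors. These meridians normally generate
$N_e$. By Lemma \ref{lem:standard} (1), $I$ surjects onto $\pi_1(W_e)$. So the
intersection of $I$ with this factor is normal in it, and contains $N_e$.

\emph{Step 2. For each $\beta\in\pi(s)$, some element of $\pi_1(W_e)$ over
$(\beta,\varphi_e(\beta))$ fixes $\alpha_e$.}
Let $T_e\subset Z_s\times Z_t$ be the open set where $\Re(v_j/u_j)>0$ for all
$j=(e,\ell)$. It contains the base point. Its fibers over $Z_s$ are convex, and
it deformation retracts onto the graph of $\varphi_e$. The map
$\pi_1(T_e\cap W_e)\to\pi_1(T_e)$ is surjective by
Lemma \ref{lem:standard} (1). Over $T_e\cap W_e$ the positive real axis avoids
the punctures, so loops in this set fix $\alpha_e$.

\emph{Step 3.}
Choose $\beta_i\in\pi(i)$ such that
$\tau_e(\gamma_e)=\varphi_e(\beta_s)^{-1}\beta_t$ for every $e$. Write
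$\gamma_e=\alpha_e^{\lambda_e}$, where $\lambda_e\in\pi_1(W_e)$ has image
$(\mu,\mu')\in\pi(s)\times\pi(t)$. By \eqref{eq:rule},
\[
\varphi_e(\mu)^{-1}\mu'=\varphi_e(\beta_s)^{-1}\beta_t.
\]
Multiply $\lambda_e$ on the left by the element given by Step 2 for
$\beta=\beta_s\mu^{-1}$. This does not change $\alpha_e^{\lambda_e}$, and the
image of $\lambda_e$ becomes $(\beta_s,\beta_t)$. Since $\pi_1(W)$ surjects onto
$\prod\pi(i)$, we now have $(\lambda_e)_e\in I\cdot\prod N_e=I$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}

We place the punctures of different edges at different scales in the cylinder
\eqref{eq:cylinder}. Choose distinct integers $k_i$ such that $k_{s_0}$ is the
largest, $k_{t_0}$ is the smallest, and the numbers $n_e=k_{s(e)}-k_{t(e)}$ are
positive and distinct. For example, if there are $m$ sinks, use $0,\dots,m-1$
for the sinks and positive multiples of $m$ for the sources. Then $n_{e_0}$ is
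the largest of the $n_e$. For $z\in V$ and $\eps>0$, put
$z^\eps=(\eps^{k_i}z_i)_i$. This multiplies $u_j/v_j$ by $\eps^{n_e}$ for
$j=(e,\ell)$.

Choose $\zeta$ so that, in addition, every non-zero restriction of a form $d_j$
or $d_j-d_k$ to a space $V_i$ is non-zero at $\zeta_i$. Choose finitely many
loops generating $\pi_1(W,\zeta)$. Choose also loops $\omega_1,\dots,\omega_q$ in
$W$ along which only the coordinate $z_{s_0}$ moves, and whose images generate
$\pi(s_0)$. This is possible by Lemma \ref{lem:standard} (1). Let
$\Lambda\subset W$ be a compact neighborhood of all these loops. Fix $\eps$ so
small that the following two conditions hold.
\begin{itemize}
\item[(S1)]
For $z\in\Lambda$ we have $z^\eps\in Y$. Moreover, there are disjoint round
annuli centered at $0$ in $\{|r|<1\}$, one for each edge $e$ and independent of
$z\in\Lambda$, which contain the punctures of $\Sigma_{z^\eps}$ belonging to $e$.
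The annulus of $e_0$ is the innermost one.
\item[(S2)]
The forms $d_j$ and $d_j-d_k$ do not vanish along the loops
$\omega_1^\eps,\dots,\omega_q^\eps$, even after multiplying the coordinate
$z_{s_0}$ by any number in $[0,1]$.
\end{itemize}
For (S2), note that by Lemma \ref{lem:slopes} the term of lowest order in $\eps$
of each of these forms comes from a vertex other than $s_0$. It is therefore
non-zero and constant along the loops. By (S2), the loops
$\omega_1^\eps,\dots,\omega_q^\eps$ lie in $Y^\circ$ and are null-homotopic in
$S$.

All these conditions survive a small real translation of $\zeta$ and of the
loops. So we may assume that $\zeta^\eps\in Y^\circ\cap Y^+$ is general. Put
$\A=\A(\zeta^\eps)$ and $G=G(\A)$, and use the notation of
Lemma \ref{lem:kernel} at $\zeta^\eps$.

By (S1), over $\Lambda$ the cylinder $\Sigma^e$, rescaled by $\eps^{n_e}$,
retracts radially onto the punctured annulus of $e$. We can thus concatenate
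paths $\gamma_e\in P_e$, following the positive real axis outside the annuli.
This defines a map $\prod_eP_e\to P$. It takes $(\alpha_e)_e$ to $\alpha$ and
commutes with monodromy along loops in $\Lambda$. In the same way, the innermost
annulus gives a homomorphism $F_{e_0}\to F$ which commutes with this monodromy.

For $\gamma\in P_{e_0}$, let $\widehat\gamma\in P$ be the concatenation of
$\gamma$ with the straight paths $\alpha_e$, $e\neq e_0$. Then
\[
\tau(\widehat\gamma)=(\tau_{e_0}(\gamma),1,\dots,1).
\]
Indeed, $\widehat\gamma$ differs from $\alpha$ only inside a disc around $r=0$
containing no puncture of an edge $e\neq e_0$. For $e_0$, the two definitions of
$\tau_{e_0}$ differ by positive rescalings and by the scalar $1-y=(1+r)^{-1}$,
which has positive real part along $\widehat\gamma$.

We claim that, for $\gamma\in\Omega_{e_0}$,
\begin{equation}
\label{eq:iff}
\rho(c(\widehat\gamma))=1\iff\tau_{e_0}(\gamma)\in\cO_0.
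\end{equation}
If $\tau_{e_0}(\gamma)\notin\cO_0$, apply Lemma \ref{lem:nontrivial}. If
$\tau_{e_0}(\gamma)\in\cO_0$, apply Lemma \ref{lem:saturation} to $\gamma$ and the
paths $\alpha_e$, $e\neq e_0$. The resulting element $\omega$ is represented by a
loop in $\Lambda$. Hence $\widehat\gamma\in\Omega$, and
Lemma \ref{lem:kernel} (1) applies. This proves \eqref{eq:iff}.

Let $\Phi$ be the free group on $\omega_1,\dots,\omega_q$. It acts on $F$,
$F_{e_0}$ and $P_{e_0}$. Denote the surjection $\Phi\to\pi(s_0)\to\pi(t_0)$ by
$\omega\mapsto\overline\omega$. Since the sinks do not move, \eqref{eq:rule} reads
\begin{equation}
\label{eq:rule0}
\tau_{e_0}(\gamma^\omega)=\overline\omega^{\,-1}\tau_{e_0}(\gamma)
\qquad(\gamma\in P_{e_0},\ \omega\in\Phi).
\end{equation}
So for each $g\in\pi(t_0)$ we can choose $\gamma_g\in\Omega_{e_0}$ with
$\tau_{e_0}(\gamma_g)=g$. Define
\[
c_g=\rho(c(\widehat{\gamma_g})).
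\]
Assertion (1) follows from \eqref{eq:iff}.

To prove (2), let $\theta:G\to E$ be a homomorphism with $E\in\cC$. Let $R$ be
the kernel of the composite $F_{e_0}\to F\to G\to E$. By (S2) and
Lemma \ref{lem:kernel} (2), there is a homomorphism $\chi:\Phi\to G$ such that
\[
\rho(w^\omega)=\chi(\omega)^{-1}\rho(w)\chi(\omega)\qquad(w\in F,\ \omega\in\Phi).
\]
Hence $R$ is $\Phi$-invariant, and $\Phi_1=\Ker(\theta\circ\chi)$ acts trivially
on $F_{e_0}/R$.

Let $\Phi_0$ be the kernel of the action of $\Phi$ on the set
$R\backslash P_{e_0}$. The group $F_{e_0}/R$ acts freely and transitively on this
set, and the action of $\Phi_1$ commutes with it. So the image of $\Phi_1$ in
$\Phi/\Phi_0$ embeds in $F_{e_0}/R$, which embeds in $E$. The group
$\Phi/\Phi_1$ also embeds in $E$. As $\cC$ is closed, $\Phi/\Phi_0\in\cC$.

Let $M\subset\pi(t_0)$ be the image of $\Phi_0$. It is a normal subgroup, and
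$\pi(t_0)/M\in\cC$. By hypothesis, there is $\omega\in\Phi_0$ with
$\overline\omega^{\,-1}g\in\cO_0$. Put $\gamma=\gamma_g^\omega$. By
\eqref{eq:iff} and \eqref{eq:rule0}, $\rho(c(\widehat\gamma))=1$. On the other
hand $\gamma=w\gamma_g$ for some $w\in R$, because $\omega\in\Phi_0$. Therefore
\[
\theta(c_g)=\theta(\rho(c(\widehat\gamma)))=1.
\]
This proves Theorem \ref{thm:criterion}. \qed

\section{The Basilica arrangement}
\label{sec:basilica}

\subsection{A double covering and its iterates}
\label{sec:double}

Let $X=\C\smallsetminus\{0,1\}$ and $\widetilde X=\C\smallsetminus\{0,\pm1\}$.
There are two maps from $\widetilde X$ to $X$: the inclusion $\iota$, and the
double covering
\[
f(\xi)=1-\xi^2.
\]
Both fix $p=(\sqrt5-1)/2$, which we take as the base point. The group
$\Gamma=\pi_1(X,p)$ is freely generated by the meridians $x$ of $0$ and $y$ of
$1$, reached along the interval $(0,1)$. In $\widetilde X$, take the meridians of
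$0$ and $1$ in the same way, and the meridian of $-1$ reached along the real axis
by passing above $0$. These three free generators are sent by $\iota_*$ to
$x,\,y,\,1$, and by $f_*$ to $y^2,\,x,\,yxy^{-1}$.

The image $D_1$ of $f_*$ is the subgroup of words with even exponent sum in $y$.
The surjective homomorphism $\psi=\iota_*\circ f_*^{-1}:D_1\to\Gamma$ is given on
a free basis by
\begin{equation}
\label{eq:psi}
\psi(y^2)=x,\qquad\psi(x)=y,\qquad\psi(yxy^{-1})=1.
\end{equation}
Let $D_n\subset\Gamma$ be the domain of the iterate $\psi^n$, with $D_0=\Gamma$.
It consists of the loops whose lift by $f^n$ starting at $p$ is closed. Let $K$
be the largest normal subgroup of $\Gamma$ contained in all $D_n$, and put
\[
\Bas=\Gamma/K.
\]
This is the iterated monodromy group of $f$ in the sense of \cite{nek}. Since $f$
is conjugate to $\xi^2-1$, it is the \emph{Basilica group} of Grigorchuk and
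\.Zuk \cite{gz}.

For a normal subgroup $N$ of $\Gamma$, put $\Psi(N)=\psi(N\cap D_1)$. This is
again a normal subgroup, and $\Psi(N')\supset\Psi(N)'$.

\begin{lemma}
\label{lem:basilica}
\begin{enumerate}
\item
$\Psi^{2k}(\Gamma^{(k)})=\Gamma$ for all $k\geq 1$.
\item
$\Bas$ belongs to none of the classes in Example \ref{ex:classes}.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:psi}, $\psi([x,y])=y$. So $\Psi(\Gamma')$ contains the normal
closure of $y$, and in particular $y^2$ and $[x,y]$. Hence $\Psi^2(\Gamma')$
contains $x$ and $y$. This is the case $k=1$. If
$\Psi^{2k}(\Gamma^{(k)})=\Gamma$, then
$\Psi^{2k}(\Gamma^{(k+1)})\supset\Gamma'$, and the claim follows by induction.

(2) We have $\Psi^n(K)\subset D_1$ for all $n$. By (1), $K$ contains no
$\Gamma^{(k)}$, so $\Bas$ is not solvable. Since $\psi^2(y^{2m})=y^m$ and odd
powers of $y$ are not in $D_1$, the image of $y$ in $\Bas$ has infinite order.
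Grigorchuk and \.Zuk \cite{gz} proved that $\Bas$ is weakly branch and not
subexponentially amenable. A weakly branch group satisfies no non-trivial law
\cite{abert}.
\end{proof}

\subsection{A twisted conjugacy class}
\label{sec:twisted}

Consider the subsets
\[
\cT=\{\psi(h)^{-1}h\mid h\in D_1\},\qquad
\cT_0=\{\psi(h)^{-1}h\mid h\in[D_1,D_1]\}
\]
of $\Gamma$. We show that $\cT$ misses an element of $\Gamma''$, although $\cT_0$
covers $\Gamma''$ in every quotient $\Gamma/M$ with $M\not\subset K$.

\begin{lemma}
\label{lem:outside}
There is an element $g\in\Gamma''$ which is not in $\cT$.
\end{lemma}

\begin{proof}
We first show that $y\notin\cT$. Suppose that $h=\psi(h)y$ with $h\in D_1$.
Measure the length of a reduced word by giving $x^{\pm1}$ the weight $3$ and
$y^{\pm1}$ the weight $2$. The reduced word of $h$ is a concatenation of blocks
of the form $x^{\pm1}$ or $y^{\pm1}x^ky^{\pm1}$. By \eqref{eq:psi},
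\[
\psi(yx^ky)=x,\quad \psi(y^{-1}x^ky^{-1})=x^{-1},\quad
\psi(yx^ky^{-1})=\psi(y^{-1}x^ky)=1.
\]
Thus $\psi$ shortens each block $x^{\pm1}$ or $y^{\pm2}$ by $1$, and every other
block by at least $4$. The equation $h=\psi(h)y$ allows a total loss of at most
$2$. So $h$ has at most two blocks, each of the form $x^{\pm1}$ or $y^{\pm2}$.

Write $h\equiv x^iy^{2j}$ modulo $\Gamma'$. Then $\psi(h)y\equiv x^jy^{i+1}$,
which forces $i=j=1$. Hence $h=xy^2$ or $h=y^2x$. But then $\psi(h)y$ is $yxy$ or
$xy^2$ respectively, a contradiction.

Next, if $g=\psi(h)^{-1}h$ belongs to $\cT\cap D_1$, then
\[
\psi(g)=\psi(hg^{-1})^{-1}\,hg^{-1}\in\cT.
\]
By Lemma \ref{lem:basilica} (1), there is $g\in\Gamma''\cap D_4$ with
$\psi^4(g)=y$. This element is not in $\cT$.
\end{proof}

The next proof uses the double commutator argument which is standard for weakly
branch groups, with the usual substitution for the Basilica group \cite{gz}.

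\begin{lemma}
\label{lem:dense}
Let $M$ be a normal subgroup of $\Gamma$ which is not contained in $K$. Then
$\Gamma''\subset M\cT_0$.
\end{lemma}

\begin{proof}
Define $\sigma:\Gamma\to D_1$ by $\sigma(x)=y^2$ and $\sigma(y)=x$. Then
$\psi\circ\sigma$ is the identity. The homomorphism
$w\mapsto\psi(y\sigma(w)y^{-1})$ sends $x$ to $x$ and $y$ to $1$, so it kills
$\Gamma'$. Since $\Gamma\smallsetminus D_1=D_1y$, we obtain
\begin{equation}
\label{eq:displace}
\psi([\sigma(w),m])=w\qquad(w\in\Gamma',\ m\in\Gamma\smallsetminus D_1).
\end{equation}

Let $n\geq 1$ be minimal with $M\not\subset D_n$, and take
$m\in M\smallsetminus D_n$. Then $m\in D_{n-1}$ and $\psi^{n-1}(m)\notin D_1$.
For $w_1,w_2\in\Gamma'$, put
\[
\mu=[[\sigma^n(w_1),m],\sigma^n(w_2)]\in M.
\]
For $0\leq k\leq n-1$, the element
\[
\psi^k(\mu)=[[\sigma^{n-k}(w_1),\psi^k(m)],\sigma^{n-k}(w_2)]
\]
lies in $\Gamma'\subset D_1$. By \eqref{eq:displace}, $\psi^n(\mu)=[w_1,w_2]$.

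Now let $g\in\Gamma''$. Multiplying elements of the above form, we find
$\mu\in M\cap D_n$ such that $\mu_k=\psi^k(\mu)$ lies in $\Gamma'$ for
$0\leq k\leq n$, and $\mu_n=g$. Put $q=\mu_{n-1}\cdots\mu_1$ and
$h=(q\mu)^{-1}$. Then $\psi(h)^{-1}=gq$, so
\[
\psi(h)^{-1}h=g\cdot q\mu^{-1}q^{-1}\in gM.
\]
It remains to check that $h\in[D_1,D_1]$. Let $i,j,k$ be the exponent sums of $h$
in the basis $y^2,\,x,\,yxy^{-1}$. Since $\psi(h)\in\Gamma'$, we have $i=j=0$.
Since $h\in\Gamma'$, we have $j+k=0$.
\end{proof}

\begin{remark}
Reducing a twisted conjugacy problem by iterating a map such as $\psi$ is the
method of Bartholdi and Nekrashevych \cite{bn} for the twisted rabbit problem.
Products of subgroups of weakly branch groups which are not closed in the
profinite topology, and their relation to twisted conjugacy classes, are studied
by D'Angeli and Rodaro \cite{dr}. We do not use the results of these papers.
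\end{remark}

\subsection{A hexagon of linear maps}
\label{sec:hexagon}

We define a linear diagram with sources $1,3,5$ and sinks $2,4,6$:
\[
V_1\xrightarrow{\varphi_{12}}V_2\xleftarrow{\varphi_{32}}V_3
\xrightarrow{\varphi_{34}}V_4\xleftarrow{\varphi_{54}}V_5
\xrightarrow{\varphi_{56}}V_6\xleftarrow{\varphi_{16}}V_1.
\]
The forms attached to a sink $t$ are listed up to scalars. They are to be
divided by their values at $\nu_t$.

Let $V_6=\C^2$, with coordinates $(\xi,\eta)$ and forms $\xi,\ \eta,\ \xi-\eta$.
Let $V_2=V_4=\C^4/\C(1,1,1,1)$, with the six forms $w_i-w_j$ of the braid
arrangement. The cross ratio
\[
\kappa(w)=\frac{(w_3-w_1)(w_4-w_2)}{(w_3-w_2)(w_4-w_1)}
\]
maps $Z_2=Z_4$ to $X$. Put $\kappa_6(\xi,\eta)=\xi/\eta$. The map
$(\kappa_6,\eta)$ identifies $Z_6$ with $X\times\C^\times$.

\smallskip

\emph{The source $1$.} Let $V_1=\C^2$, let $\varphi_{16}$ be the identity, and put
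\[
\varphi_{12}(\xi,\eta)=(0,\xi,\xi+\eta,\eta),\qquad
\nu_1=\nu_6=(p,1),\qquad \nu_2=(0,p,p+1,1).
\]
Then $(\xi/\eta,\eta)$ identifies $Z_1$ with $\widetilde X\times\C^\times$, and
\begin{equation}
\label{eq:k1}
\kappa\circ\varphi_{12}=f(\xi/\eta),\qquad
\kappa_6\circ\varphi_{16}=\iota(\xi/\eta).
\end{equation}

\emph{The source $3$.} Put $(m_1,m_2,m_3,m_4)=(\sqrt5-2,\,1,\,1,\,-\sqrt5)$. These
numbers have sum zero. Let
\[
V_3=\{w\in V_2\mid m_1w_1+m_2w_2+m_3w_3+m_4w_4=0\}.
\]
This plane contains $\nu_2$. Put $\nu_3=\nu_2$, and let $\varphi_{32}$ be the
inclusion. All $m_i$ and all $m_i+m_j$ are non-zero. Hence $V_3$ contains none of
the seven intersection lines of the braid arrangement, and the six forms remain
pairwise non-proportional on $V_3$. Define $w'=\varphi_{34}(w)$ by
\[
w'=\bigl(m_2m_3(w_2-w_3),\ m_3m_1(w_3-w_1),\ m_1m_2(w_1-w_2),\ 0\bigr),
\]
and put $\nu_4=\varphi_{34}(\nu_3)$. This is Maxwell's classical reciprocal
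figure of a complete quadrangle. The equation of $V_3$ gives
\begin{equation}
\label{eq:reciprocal}
\begin{split}
w_1'-w_2'&=m_3m_4(w_3-w_4),\\
w_2'-w_3'&=m_1m_4(w_1-w_4),\\
w_3'-w_1'&=m_2m_4(w_2-w_4).
\end{split}
\end{equation}
Thus $w_i'-w_j'$ is a non-zero multiple of $w_k-w_l$ whenever
$\{i,j,k,l\}=\{1,2,3,4\}$. It follows that $Z_3=V_3\cap Z_2$. Substituting these
formulas in $\kappa$ gives
\begin{equation}
\label{eq:k3}
\kappa\circ\varphi_{34}=\kappa\circ\varphi_{32}.
\end{equation}
In particular $\kappa(\nu_4)=\kappa(\nu_2)=f(p)=p$.

\smallskip

\emph{The source $5$.} Let $V_5\subset V_4$ be the plane spanned by $\nu_4$ and
$(0,0,0,1)$. Put $\nu_5=\nu_4$, and let $\varphi_{54}$ be the inclusion. On $V_5$
the ratio $(w_3-w_1)/(w_3-w_2)$ is a real constant $k_0$. Put
\[
\varphi_{56}(w)=k_1\bigl(k_0(w_4-w_2),\ w_4-w_1\bigr),
\]
where $k_1$ is chosen so that the second coordinate is $1$ at $\nu_5$. Then
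\begin{equation}
\label{eq:k5}
\kappa_6\circ\varphi_{56}=\kappa\circ\varphi_{54}.
\end{equation}
Hence $\varphi_{56}(\nu_5)=(p,1)=\nu_6$ and $Z_5=V_5\cap Z_4$. So the hexagon
closes up because $p$ is a fixed point of $f$.

\smallskip

Condition ($*$) holds, since $\varphi_{32}$, $\varphi_{34}$ and $\varphi_{16}$
keep the forms distinct. Let $e_0$ be the edge from $1$ to $6$. The homomorphism
$\varphi_{16}:\pi(1)\to\pi(6)$ is surjective. We regard $\Gamma$ as the subgroup
$\Gamma\times\{0\}$ of $\pi(6)=\Gamma\times\Z$.

\begin{proposition}
\label{prop:hexagon}
For this diagram, $\cT_0\subset\cO_0\cap\Gamma\subset\cT$.
\end{proposition}

\begin{proof}
By definition, $\cO_0$ consists of the elements
$\varphi_{16}(\beta_1)^{-1}\varphi_{56}(\beta_5)$, where $\beta_i\in\pi(i)$
($i=1,3,5$) satisfy
\begin{equation}
\label{eq:chain}
\varphi_{12}(\beta_1)=\varphi_{32}(\beta_3),\qquad
\varphi_{34}(\beta_3)=\varphi_{54}(\beta_5).
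\end{equation}
Let $\beta\in\pi_1(\widetilde X)$ be the first component of $\beta_1$, and put
$h=f_*(\beta)$. By \eqref{eq:k1}, \eqref{eq:k3} and \eqref{eq:k5}, the
$\Gamma$-components of $\varphi_{16}(\beta_1)$ and $\varphi_{56}(\beta_5)$ are
$\psi(h)$ and $h$. This proves the second inclusion.

For the first inclusion, let $h\in[D_1,D_1]$. Put $\beta=f_*^{-1}(h)$ and
$\beta_1=(\beta,0)$. Then $\varphi_{12}(\beta_1)$ lies in the commutator subgroup
of $\pi(2)$. We shall solve \eqref{eq:chain}. Consider
\[
Q=\{w\in V_2\mid (w_1-w_4)(w_2-w_4)(w_3-w_4)\neq 0\}\simeq(\C^\times)^3.
\]
The kernel of $\pi(3)\to\pi_1(V_3\cap Q)$ is normally generated by meridians of
the other three lines in $V_3$. These map to meridians of the other three planes
in $V_2$, which normally generate the kernel of $\pi(2)\to\pi_1(Q)=\Z^3$. By
Lemma \ref{lem:standard} (2), $\pi(3)\to\pi(2)$ is surjective. So the first
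kernel maps onto the second, which contains $\varphi_{12}(\beta_1)$. Hence there
is $\beta_3\in\pi(3)$ which is trivial in $\pi_1(V_3\cap Q)$ and satisfies the
first equation of \eqref{eq:chain}.

Forgetting the fourth coordinate makes $Z_4$ a fiber bundle over the space of
three distinct points in $\C$ modulo translation \cite{fn}. By
\eqref{eq:reciprocal}, the composite of $\varphi_{34}$ with this projection
extends to $V_3\cap Q$. So $\varphi_{34}(\beta_3)$ has trivial image in the
fundamental group of the base. It is therefore represented by a loop in the fiber
through $\nu_4$. This fiber is contained in $Z_5$, which gives $\beta_5$.

The six forms have winding number zero along $\varphi_{12}(\beta_1)$, hence along
$\beta_3$, and hence along $\varphi_{34}(\beta_3)=\varphi_{54}(\beta_5)$. Since
$\eta\circ\varphi_{56}$ is a multiple of $w_4-w_1$, the $\Z$-component of
$\varphi_{56}(\beta_5)$ is zero. Thus
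$\varphi_{16}(\beta_1)^{-1}\varphi_{56}(\beta_5)=\psi(h)^{-1}h$.
\end{proof}

\subsection{The group of the Basilica arrangement}
\label{sec:conclusion}

Let $\A_\Bas$ be an arrangement given by Theorem \ref{thm:criterion} for the
hexagon. Here $n=2+4\cdot 6+2\cdot 3=32$, so $\A_\Bas$ consists of at most $527$
real lines.

\begin{theorem}
\label{thm:main}
The group $G=G(\A_\Bas)$ has an element $c\neq 1$ with the following properties.
\begin{enumerate}
\item
If $\cC$ is a closed class not containing the Basilica group, then every
homomorphism from $G$ to a group in $\cC$ kills $c$.
\item
The element $c$ dies in every subexponentially amenable quotient of $G$, in every
torsion quotient, and in every quotient satisfying a non-trivial law.
\item
The element $c$ lies in every term of the derived series of $G$. Neither $G$ nor
the fundamental group of the Milnor fiber of $\A_\Bas$ is residually solvable.
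\end{enumerate}
\end{theorem}

\begin{proof}
Take $g\in\Gamma''\smallsetminus\cT$ as in Lemma \ref{lem:outside}, and put
$c=c_g$. By Proposition \ref{prop:hexagon}, $g\notin\cO_0$. So $c\neq 1$ by
Theorem \ref{thm:criterion} (1).

(1) Let $M$ be a normal subgroup of $\pi(6)$ with $\pi(6)/M\in\cC$. Then
$\Gamma/(M\cap\Gamma)\in\cC$. Since $\Bas=\Gamma/K\notin\cC$, the subgroup
$M\cap\Gamma$ is not contained in $K$. By Lemma \ref{lem:dense} and
Proposition \ref{prop:hexagon},
\[
g\in(M\cap\Gamma)\cT_0\subset M\cO_0.
\]
Now apply Theorem \ref{thm:criterion} (2).

(2) This follows from (1) and Lemma \ref{lem:basilica} (2).

(3) Apply (1) to the class of solvable groups. It gives $c\in G^{(k)}$ for all
$k$. The Milnor fiber is a cyclic covering of the complement, so its fundamental
group is a subgroup of $G$ containing $G'$. The $k$-th derived subgroup of this
subgroup contains $G^{(k+1)}$, and hence contains $c$.
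\end{proof}

\begin{remark}
The cited results on the Basilica group are needed only for subexponentially
amenable quotients and for laws. The assertions about solvable, finite and
torsion quotients do not depend on them. Since finitely generated linear groups
are residually finite, $c$ also acts trivially in every local system of finite
rank over a field.
\end{remark}

\begin{remark}
The Basilica group is amenable \cite{bv}, so Theorem \ref{thm:main} does not
cover all amenable quotients. We have not tried to minimize the number of lines.
The following questions are not answered here.
\begin{itemize}
\item[(1)]
Is every arrangement group residually amenable?
\item[(2)]
Is the group of every $K(\pi,1)$ arrangement residually solvable?
\end{itemize}
\end{remark}

\end{document}
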